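# Borel summability of WKB solutions in arbitrary rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the summability conjecture of exact WKB analysis for linear systems of any rank with smooth spectral curve and nondegenerate poles. In every direction, the formal WKB solutions are Borel summable in the perturbation parameter at every point off the spectral network, even when the network is dense. In all but countably many directions, all Voros symbols are Borel summable, and parallel transport is a convergent product of unipotent factors attached to the walls.

## 1. Introduction

### Previous results

Lastra and Malek [LM] proved parametric multisummability for a class of Cauchy problems in which the parameter can be absorbed into the time variable. They observed that little is known about summability in a perturbation parameter, and cited the WKB examples of Suzuki and Takei [ST, T]. Takei [T] sets the problem for linear equations of arbitrary order $n$. For $n\ge3$, even the case of one Gevrey level has remained open.

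For $n=2$, summability off the Stokes graph is due to Dunster–Lutz–Schäfke [DLS], Koike–Schäfke (unpublished), Nemes [Ne1] and Nikolaev [Ni1]. See [Ni3, AMNO] for later developments.

For $n\ge3$, Stokes curves cross and create new ones [BNR]. This led to the virtual turning points of Aoki–Kawai–Takei (see [HKT]) and the spectral networks of Gaiotto–Moore–Neitzke [GMN]. The conjecture is that WKB solutions are summable off the network. Hollands and Neitzke [HN] write that the higher-order theory "is still conjectural, mainly because it has not yet been proven that the local WKB series are Borel summable". Kuwagaki [Ku] constructed the networks for a dense set of phases in order to formulate the conjecture.

The best general results that I know are these:

- Nemes [Ne2] treats characteristic equations $y^n=f(x)$, on domains containing an infinite sector without turning points.
- Nikolaev [Ni2] treats systems on domains invariant under all the characteristic flows at once.

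Neither treats new Stokes curves. Special equations can also be studied through integral representations [AKT].

### Setting

Let $X$ be a compact connected Riemann surface minus a finite, possibly empty, set of punctures. On a holomorphic bundle of rank $n\ge2$ over $X\times\{|\hbar|<h_0\}$, consider a system given in local frames by
$$\hbar\,d\psi=A(x,\hbar)\psi,\qquad A=A_0+\hbar A_1+\cdots,\tag{1}$$
where $A$ is a matrix of holomorphic 1-forms. Let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $A_0$. Put $\Lambda=\operatorname{diag}(\lambda_j)$ and $\lambda_{ij}=\lambda_j-\lambda_i$. These labels are local, and all constructions commute with relabelling. An *eigenframe* is a frame in which $A=\Lambda+\hbar B(x,\hbar)$. We assume:

**(H1)** The spectral curve $\Sigma=\{\det(\lambda-A_0)=0\}\subset T^*X$ is reduced and smooth.

**(H2)** Near each puncture $x=0$, the $\lambda_j$ are meromorphic in a root of $x$. There is an eigenframe, whose vectors are permuted by the monodromy, in which $|B|+|dx/x|\le C|\lambda_{ij}|$ for all $i\ne j$, uniformly in $\hbar$.

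A *turning point* is a point where two eigenvalues coincide. There are finitely many, and their ramification may be of any order. Other points are *ordinary*.

Hypothesis (H2) holds at every pole whose leading coefficient has distinct eigenvalues at $\hbar=0$. Both hypotheses hold for the Berk–Nevins–Roberts equation, and for $\hbar^n\psi^{(n)}=V(x)\psi$ with $V$ a squarefree polynomial. The example of [ST] violates (H2) and has a second Gevrey level.

Along a path of ordinary points starting at $x_0$, (1) has a formal fundamental solution
$$\hat G(x,\hbar)\exp\Big(\hbar^{-1}\int_{x_0}^x\Lambda\Big).$$
We normalize it by $\hat G_{jj}(x_0)=1$ in an eigenframe. The *WKB projectors* $\hat P_j=\hat Ge_{jj}\hat G^{-1}$ do not depend on the normalization. If the path lifts to a loop on sheet $j$, the final value of $\hat G_{jj}$ is the *Voros symbol* of that loop, without its exponential factor.

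### The network

Fix $\theta$. An *$ij$-trajectory* is an oriented curve along which $e^{-\mathrm i\theta}\lambda_{ij}>0$. It stops if it reaches a turning point. The *action* of an arc is $\int e^{-\mathrm i\theta}\lambda_{ij}$.

*Walls* are trajectories that contain their initial point and are continued forward as far as possible. They carry a *mass*, which increases by the action. They are generated by three rules.

* **(W1)** An $ij$-trajectory issuing from a turning point $p$ with $\lambda_i(p)=\lambda_j(p)$ is a wall of initial mass $0$.
* **(W2)** If an $ik$-wall and a $kj$-wall, $i\neq j$, share an ordinary point, the $ij$-trajectory starting there is a wall. Its initial mass is the sum of their masses.
* **(W3)** If a wall ends at a turning point with mass $m$, all trajectories issuing from that point are walls of initial mass $m$.

The spectral network $W_\theta$ is the union of the walls. Let $m_{ij}(x)\le\infty$ be the infimum of the masses at $x$ of $ij$-walls through $x$, and let $m(x)=\min_{i\ne j}m_{ij}(x)$.

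Let $\Theta$ be the countable set of arguments of the nonzero integrals of $\lambda$ over integral 1-chains in $\Sigma$ whose boundary lies over turning points. By induction, the mass of an $ij$-wall at $x$ is the integral of $e^{-\mathrm i\theta}\lambda$ over a chain with boundary $x^{(j)}-x^{(i)}$ plus points over turning points. This has three consequences:

- $W_\theta$ has measure zero.
- An ordinary point lies on $W_\theta$ for only countably many $\theta$.
- For $\theta\notin\Theta$, rule (W3) never applies, and the labels of the walls through an ordinary point contain no cycle $i_1i_2,\,i_2i_3,\dots,i_ki_1$.

### The theorem

For $\hat f=\sum f_k\hbar^k$ put $\mathcal B\hat f=\sum f_k\xi^k/k!$. Call $\hat f$ *Borel summable in direction $\theta$* if $\mathcal B\hat f$ converges near $0$, continues analytically along $e^{\mathrm i\theta}[0,\infty)$, and
$$\mathcal S\hat f=\hbar^{-1}\int_0^{e^{\mathrm i\theta}\infty}e^{-\xi/\hbar}\,\mathcal B\hat f(\xi)\,d\xi$$
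converges absolutely for large $\operatorname{Re}(e^{\mathrm i\theta}/\hbar)$.

**Theorem.** *Assume (H1) and (H2).*

**(a)** *For every $\theta$ and every ordinary $x$, the Borel transform $\mathcal B\hat P_j(x)$ continues analytically along $e^{\mathrm i\theta}[0,m(x))$. If $x\notin W_\theta$, then $\hat P_j(x)$ is Borel summable in direction $\theta$.*

*On the interior of $X\setminus W_\theta$, locally uniformly, the Borel transforms extend to a half-strip with exponential growth, and the WKB solutions sum to exact solutions of (1).*

**(b)** *Let $\theta\notin\Theta$, and let $\gamma$ be any path of ordinary points with endpoints $x_0,x_1\notin W_\theta$. Then $\hat G(x_1)$ is Borel summable in direction $\theta$. In particular, all Voros symbols are.*

**(c)** *In (b), put $\Psi_0=\mathcal S\hat G(x_0)$ and $\Psi_1=\mathcal S\hat G(x_1)\exp(\hbar^{-1}\int_\gamma\Lambda)$. Let $\operatorname{Hol}_\gamma$ be the parallel transport of (1). After a small perturbation of $\gamma$ with fixed endpoints, and for large $\operatorname{Re}(e^{\mathrm i\theta}/\hbar)$,*
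$$\Psi_1=\operatorname{Hol}_\gamma\,\Psi_0\prod_tC_t(\hbar),\qquad \sum_t|C_t-\mathbf 1|<\infty .$$
*The product is ordered and runs over countably many $t$ with $\gamma(t)\in W_\theta$. Each $C_t$ is unipotent, and $(C_t-\mathbf 1)_{ij}=0$ unless an $ij$-wall passes through $\gamma(t)$.*

No finiteness, transversality or non-recurrence of the network is assumed. I make no claim about singular spectral curves, or about other sheets of the Borel plane.

### Method

As in the Ramis–Sibuya method of [LM], we start from local solutions with exponentially small discrepancies. We correct them modulo $e^{-L/\hbar}$ for increasing $L$, and allow the $ij$ entry of a jump matrix to be nonzero only on $ij$-trajectories. Each step is then a linear transport problem. A quadratic interaction estimate gives bounds independent of $L$. Only afterwards do we show that the jumps lie on $W_\theta$.

Several ideas are borrowed. The filtration by mass comes from [KS, GMN, Ku], and integration along trajectories from the rank two theory. The use of parametrices follows Deift and Zhou. The interaction estimate is modelled on Glimm's estimate for conservation laws.

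## 2. Truncated Laplace transforms

Rotating $\hbar$, assume $\theta=0$. Put $\eta=1/\hbar$ and $T^s=e^{-s\eta}$. For a large constant $R_0$ let
$$\mathcal A_\infty=H^\infty(\operatorname{Re}\eta>R_0),\qquad \mathcal A_L=\mathcal A_\infty/T^L\mathcal A_\infty .$$
Through the Laplace transform, $\mathcal A_L$ acts on $L^2((0,L),e^{-2R\xi}d\xi)$ for $R\ge R_0$. Here $T^s$ acts by translation and $\hbar$ by $\int_0^\xi$. Let $\|\cdot\|_R$ be the operator norm.

By Sarason's theorem [Sa], for $L<\infty$ the algebra $\mathcal A_L$ is the full commutant of the translations, and $\|\cdot\|_R$ is the quotient norm from $H^\infty(\operatorname{Re}\eta>R)$. Thus
$$\|f\|_{R'}\le\|f\|_R\le e^{(R'-R)L}\|f\|_{R'}\quad(R\le R'),\qquad \|T^s\|_R\le e^{-sR}.\tag{2}$$
The operator $\hbar$ is injective with dense range. It is quasinilpotent if $L<\infty$.

The *kernel* $\mathcal Bf$ of $f$ is $f$ applied to the constant function $1$. The *valuation* of $f$ is $\nu(f)=\sup\{s:f\in T^s\mathcal A_L\}$, with $\nu(0)=\infty$.

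For $L<\infty$, let $\mathcal O_L$ be the subalgebra of elements whose kernel is analytic on $[0,L]$. Such an element has an expansion in $\mathbb C[[\hbar]]$, and its kernel continues the Borel transform of that expansion. The algebra $\mathcal O_L$ is closed under exponentials, and under inverses when the constant term is nonzero. To see this, sum the convolution series on a convex neighbourhood of $[0,L]$.

**Regularity conventions.** An $\mathcal A_L$-valued function $f(x)$ is *smooth* if for every $k$ some $\hbar^Nf$ is $C^k$ in norm. Its derivatives lie in $\mathcal A_L[\eta]$. For example, $T^s$ is smooth in $s\ge0$.

If $f$ is bounded and $\hbar^Nf$ has a limit, then $f$ has a strong operator limit, because $\hbar$ has dense range. Boundary values are taken in this sense. For the same reason, a bounded $f$ is holomorphic if $\hbar^Nf$ is. Integrals are strong integrals.

**Truncation.** Let $\hat f$ be a Gevrey series, meaning that $\mathcal B\hat f$ converges. Its *truncation* is $\eta\int_0^\infty e^{-\eta\xi}\chi\,\mathcal B\hat f\,d\xi$, where $\chi$ is a smooth cutoff of small support, equal to $1$ near $0$.

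Call a quantity *negligible* if, for some fixed $c>0$, it is $T^cO(|\eta|^{-k})$ for every $k$, uniformly in $x$. A polynomial differential identity between Gevrey series, with coefficients holomorphic in $\hbar$, holds for the truncations up to a negligible error. Indeed, the kernel of the error is smooth, vanishes near $0$, and has all derivatives $O(e^{R_0\xi/2})$.

**The Riccati equation.** Split the indices of an eigenframe into two blocks. The graph of a matrix $Z$ is invariant under (1) exactly when
$$\lambda_{ij}Z_{ij}=\hbar\,(-dZ+B_{21}+B_{22}Z-ZB_{11}-ZB_{12}Z)_{ij}.\tag{3}$$

**Lemma 1.** *Suppose $B$ and the $1/\lambda_{ij}$ are bounded on a coordinate disc $|x|<\varrho\le1$.*

1. *The unique formal solution $\hat Z$ of (3) is Gevrey on $|x|\le\varrho/2$. The constants depend only on $n,\varrho,h_0$ and the bounds.*
2. *Let $Z$ be a bounded holomorphic solution over $\mathcal A_L$, with $L\le\infty$. For $|x|\le\varrho/2$, its kernel continues $\mathcal B\hat Z$ to a neighbourhood of $[0,L)$ of fixed width, with exponential growth.*

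*Proof.* If $f=f_0+\hbar f_1$ with $f_0\in\mathbb C$, put $\tau f=f_1$. Letting $\eta\to+\infty$ shows that $|f_0|\le\|f\|$. Since $\tau(fg)=f_0\,\tau g+(\tau f)g$, we get
$$\|\tau^N(fg)\|\le\sum_{k\le N}\|\tau^kf\|\,\|\tau^{N-k}g\|.$$
By induction, (3) shows that every $\tau^NZ$ exists. Following [CRSS], use the Nagumo norms
$$z_N=\sup_x\,(\varrho-|x|)^N\|\tau^NZ(x)\|/N!.$$
Cauchy's inequality gives
$$\sup(\varrho-|x|)^{N+1}\|f'\|\le e(N+1)\sup(\varrho-|x|)^N\|f\|.$$
Hence (3) yields
$$z_{N+1}\le C^{N+1}+\sum_{i+j=N}C^{i+1}z_j+\sum_{i+j+k=N}C^{i+1}z_jz_k .$$
So $\sum z_Nt^N$ is majorized by the solution of an analytic implicit equation, and $z_N\le C_1^{N+1}$.

The same recursion bounds the coefficients of $\hat Z$, which proves (1). For (2), note that $\partial_\xi^N\mathcal BZ=\mathcal B\tau^NZ$. Sobolev's inequality then gives $|\partial_\xi^N\mathcal BZ|\le C_2^{N+1}N!\,e^{R_0\xi}$. ∎

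For a matrix $G$ whose columns are indexed by the sheets, put
$$\nabla G=dG-\eta AG+\eta G\Lambda .$$
Then
$$\nabla(Gg)=(\nabla G)g+G\,(dg-\eta[\Lambda,g]).\tag{4}$$
A *WKB frame* is a holomorphic invertible $G$ with $\nabla G=G\beta$ and $\beta$ diagonal. In an eigenframe, let $\hat Y$ be the formal WKB frame with diagonal $\mathbf 1$. Its columns come from (3), and its $\beta$ is $-\operatorname{diag}(B\hat Y)$.

**Corollary 2.** *Let $L<\infty$, and let $G$ be a WKB frame over $\mathcal A_L$ on an open set of ordinary points. In an eigenframe, $G=Y\delta$, where $\delta$ is diagonal and $Y$ has entries in $\mathcal O_L$ and expansion $\hat Y$. If $G^{\pm1}$ are bounded near an ordinary boundary point, so are the inverses of the principal minors of $G$.*

*Proof.* The equation shows that $G_{ij}\in\hbar\mathcal A_L$ for $i\ne j$. Since $\hbar$ is quasinilpotent, each $G_{jj}$ is invertible. Apply Lemma 1 to the $j$th column divided by $G_{jj}$.

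Near the boundary point, $\hat Y$ is uniformly Gevrey. So $\delta^{\pm1}$ and the inverse minors are bounded modulo some $T^\epsilon$. A Neumann series in $T^\epsilon$ finishes the proof. ∎

## 3. A parametrix

Fix a smooth conformal metric on $X$ that is comparable to $\min|\lambda_{ij}|$ near the punctures. Lengths, and bounds on 1-forms, refer to this metric.

Near a turning point $p$, put $S_j=\int_p^x\lambda_j$ and $S_{ij}=S_j-S_i$. Sheets with the same value $\lambda_j(p)$ form a *cluster*. In a small disc about $p$, consider the sets $\{S_{ij}>0\}$ with $i,j$ in one cluster. They form finitely many arcs from $p$ to the boundary, disjoint except at $p$. We call these arcs *primary edges*.

Let $\Gamma_0$ be a finite graph consisting of the primary edges, the boundaries of the discs, and further compact analytic arcs. We choose the further arcs so that each face outside the discs is a disc or punctured disc, with an eigenframe near its closure. At a puncture we use the frame of (H2).

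Subdivide so that on each open edge $e$, each $\operatorname{Im}\lambda_{ij}|_e$ vanishes identically or nowhere. Write $i\sim_ej$ in the first case. This is an equivalence relation. For a matrix $M$ on $e$, let $M^\perp$ be the part formed by the entries with $i\not\sim_ej$.

**Proposition 3.** *For small enough discs and large enough $R_0$, there exist $c>0$ and a holomorphic invertible matrix $F$ over $\mathcal A_\infty$ on $X\setminus\Gamma_0$ with these properties.*

1. *$\nabla F=F(b+a)$, where $b$ is diagonal, and $b$ and $T^{-c}a$ are bounded.*
2. *On each edge $F_+=F_-J$, where $J=J^0+J^1$, and $(J^0)^{\pm1}$ and $T^{-c}J^1$ are bounded. The matrix $J^0$ is diagonal except on primary edges. There $J^0_{ij}=n_{ij}T^{S_{ij}}$ with integers $n_{ij}$. These satisfy $n_{jj}=\pm1$, and $n_{ij}=0$ for $i\ne j$ unless $i,j$ lie in one cluster and $S_{ij}>0$.*
3. *Away from turning points, $F^{\pm1}$ are locally bounded and smooth up to the edges. Near turning points, $\hbar^NF^{\pm1}$ and $\hbar^NdF$ are bounded for some $N$.*

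In particular, $(J^0)^\perp=0$.

*Proof.* **Outer faces.** Let $F$ be the truncation of $\hat Y$, and let $b=-\operatorname{diag}(BF)$. Near a puncture the metric is comparable to $|x|^{-k}|dx|$ with $k\ge1$. By (H2), Lemma 1 applies uniformly on discs of fixed radius in the coordinate $\int x^{-k}dx$. So $\hat Y$ is uniformly Gevrey, and by (3) so are the series $\lambda_{ij}\hat Y_{ij}$. Hence $F=\mathbf 1+O(\hbar)$, and $\nabla F-Fb$ is negligible.

**An amplitude at a turning point.** Use a coordinate $x$ centred at $p$, and a fibre coordinate $y$. Adding a constant multiple of $x\mathbf 1$ to $A$ and $\Lambda$ changes neither $\nabla$ nor $\lambda_{ij}$. By (H1), we may therefore assume that $\partial_x\det(y-A_0)\neq0$ at every point $(0,y_0)\in\Sigma$. Each cluster is then a graph $x=\phi(y)$.

We claim that there are vector-valued Gevrey series $\mathsf u(y)$ and $\mathsf v(x,y)$, with $\mathsf u_0(y_0)\neq0$, such that
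$$(y-A)\mathsf u=(x-\phi(y)+\hbar\partial_y)\mathsf v.\tag{5}$$
Use the coordinates $t=x-\phi(y)$ and $y$. The derivative in (5) becomes $\mathcal D=\partial_y-\phi'\partial_t$. Write
$$y-A=M_0(y)-tM_1(t,y)-\hbar M_2(t,y,\hbar).$$
By the assumption on the determinant, $M_0$ has corank one, and its left and right null vectors $\mathsf l,\mathsf r$ satisfy $\mathsf lM_1\mathsf r\ne0$ at $t=0$.

Put $\mathsf u=\alpha\mathsf r+\mathsf u^*$, with $\mathsf u^*$ in a fixed complement of $\mathsf r(y_0)$. Put $\mathsf v=\mathsf w-M_1\mathsf u$. Then (5) reads
$$M_0\mathsf u^*-t\mathsf w=\hbar\mathsf h,\qquad \mathsf h=M_2\mathsf u+\mathcal D(\mathsf w-M_1\mathsf u).$$
This equation determines $\mathsf z=(\mathsf u^*,\mathsf w)$ from $\hbar\mathsf h$, provided $\mathsf l\mathsf h|_{t=0}=0$. The solution operator is bounded in the supremum norms on bidiscs with radius in a fixed interval $[\varrho/2,\varrho]$.

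The proviso is a linear first-order ODE in $y$ for $\omega=\mathsf l(M_1\mathsf u-\mathsf w)|_{t=0}$. Its inhomogeneous term is bounded by $\mathsf z$, since the only derivative it contains is $\partial_t\mathsf w|_{t=0}$. Solve it with $\omega(y_0)=1$. Because $\mathsf lM_1\mathsf r\neq0$, this expresses $\alpha$ as a bounded affine function of $\mathsf z$.

We are left with an equation $\mathsf z=\hbar(\mathsf z_*+\mathcal L\mathsf z)$. Here $\mathsf z_*$ and $\mathcal L$ are holomorphic in $\hbar$, and $\mathcal L$ has norm at most $C/(\varrho_1-\varrho_2)$ from radius $\varrho_1$ to radius $\varrho_2$. Thus $\|\mathcal L^k\mathsf z_*\|\le C(Ck)^k$ at radius $\varrho/2$. So $\mathsf z=\sum\hbar^{k+1}\mathcal L^k\mathsf z_*$ is Gevrey, which proves the claim. From now on, $\mathsf u$ and $\mathsf v$ denote the truncations.

**The local frame.** Put $\Phi=xy-\int_{y_0}^y\phi$. Its critical points in $y$ are the $\lambda_j(x)$ of the cluster, and its critical values are the $S_j(x)$. Fix a small $c_1$, and a cutoff $\chi$ equal to $1$ on $[0,c_1]$ and to $0$ beyond $2c_1$. Shrink the disc so that $|S_j|<c_1/4$.

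For $x$ off the primary edges, let $y^\pm(x,\xi)$ be the two roots of $\Phi=S_j-\xi$ that merge at $\lambda_j$ when $\xi=0$. For holomorphic $f(x,y)$, put
$$I_j[f]=\int_{y^-}^{y^+}f\,dy,\qquad \langle f\rangle_j=\eta^{3/2}\int_0^\infty e^{-\eta\xi}\chi(\xi)\,I_j[f]\,d\xi .$$
Define the $j$th column of $F$ to be $\langle\mathsf u\rangle_j$. It is $O(|\eta|^{3/2})$ uniformly in $x$.

Differentiating the endpoints gives
$$\partial_xI_j[f]=I_j[f_x]+\partial_\xi I_j[(y-\lambda_j)f],\qquad \partial_\xi I_j[\Phi_yf]=-I_j[f_y].$$
The roots are uniformly smooth on the support of $\chi'$. So, up to negligible terms,
$$\partial_x\langle f\rangle_j=\langle f_x+\eta(y-\lambda_j)f\rangle_j,\qquad\langle\eta\Phi_yf+f_y\rangle_j=0.\tag{6}$$
By (5) and (6), $\nabla F$ is negligible. The first identity in (6) also gives the bound on $dF$. By iteration, it gives smoothness up to the edges.

Passing a critical value on the other side changes the cycle $[y^+]-[y^-]$ by an integer multiple of the cycle vanishing there. So on a primary edge
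$$I_j^+(\xi)=\sum_in_{ij}I_i^-(\xi-S_{ij}),$$
with $n_{ij}$ as in the statement, and with $I_i=0$ for negative arguments. The discrepancy between the shifted cutoffs is supported away from the critical values. Hence $F_+-F_-J^0$ is negligible.

For $x$ bounded away from $0$, the critical points are uniformly nondegenerate. Thus $|\partial_\xi^kI_j|\le Cd^{1/2-k}$ for $k=1,2$, where $d$ is the distance from $S_j-\xi$ to the critical values. Integrate by parts once, and once more outside $\{d<1/|\eta|\}$. This gives $F=O(1)$.

At a point inside a face, Watson's lemma shows that the columns of $F$ tend to a basis of eigenvectors as $\eta\to\infty$ in the half-plane. Up to negligible terms, $d\det F=\eta\operatorname{tr}(A-A_0)\det F$, and $\det F$ changes only by a sign across primary edges. So $|\det F|$ is bounded below on the whole disc when $R_0$ is large.

Therefore $F^{-1}$ is bounded away from $p$, and polynomially bounded in $\eta$ near $p$. With $b=0$, both $a=F^{-1}\nabla F$ and $J^1$ are negligible.

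**The remaining edges.** Each of these borders an outer face, whose frame extends across the edge. For small $c$, the frames on both sides are WKB frames over $\mathcal A_c$. By Corollary 2, $J$ is diagonal modulo $T^c$. Take $J^0=\operatorname{diag}J$, and increase $R_0$ so that $(J^0)^{-1}$ is bounded. ∎

From now on, constants $C$ depend only on the system and the parametrix.

## 4. Transport along broken trajectories

A *broken trajectory* is a concatenation of trajectory arcs that avoids the vertices of $\Gamma_0$ except at its ends. Its label may change from $i'j'$ to $ij$ only when it crosses a primary edge $e$, and only if
$$i\sim_ei',\qquad j\sim_ej',\qquad S_{ij}-S_{i'j'}\ge0 .$$
Both arcs cross $e$ in the same direction, because $\operatorname{Im}\lambda_{ij}|_e=\operatorname{Im}\lambda_{i'j'}|_e$. By Proposition 3, conjugation by $(J^0)^{\pm1}$ feeds an entry $i'j'$ with $i'\not\sim_ej'$ only into entries $ij$ of this kind.

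**Lemma 4.** *There exist $s_0,N>0$ with the following properties. Call a trajectory arc of action at most $s_0$, together with its endpoints, a piece.*

1. *A piece has length at most $N$. There are at most $N$ points through which two given pieces pass along different curve germs. A similar bound holds for a piece and a fixed compact analytic arc.*
2. *A broken trajectory of action at most $s_0$ crosses $\Gamma_0$ at most $N$ times.*

*Proof.* Cover $X$ by finitely many coordinate discs, including enlarged discs about the turning points, and by sectors at the punctures. Action dominates length in the metric $\min|\lambda_{ij}|$. This metric vanishes only at turning points, and it dominates a multiple of $|dx/x|$ at punctures. So for small $s_0$, every broken trajectory of action at most $s_0$ lies in one chart. If it meets a primary edge, it lies in the enlarged disc.

On each chart, the finitely many branches of the primitives $S_{ij}$ of $\lambda_{ij}$ are definable in $\mathbb R_{\mathrm{an},\exp}$. This structure is o-minimal [DM], so the number of connected components in a definable family is bounded.

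Apply this to the intersections of the level sets of $\operatorname{Im}S_{ij}$ with each other, with fixed arcs, and with lines. Distinct analytic curve germs meet in isolated points, so we obtain the intersection bounds. The length bound follows from the Cauchy–Crofton formula near turning points, and from the choice of metric elsewhere.

For (2), note that along a broken trajectory in a chart, $\operatorname{Im}S_{ij}$ is constant and $\operatorname{Re}S_{ij}$ strictly increases. So no pair (point, label) recurs. The number of such pairs on $\Gamma_0$, with transversal crossing and a given value of $\operatorname{Im}S_{ij}$, is bounded. ∎

Consequently, the broken trajectories of action at most $s$ that start, or end, at a given point form a tree with at most $C^{1+s}$ branches. Each branch has length, and number of crossings with $\Gamma_0$, at most $C(1+s)$. In particular, no branch reaches a puncture.

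A graph $\Gamma$ is *admissible* if it is obtained from $\Gamma_0$ by adding finitely many compact trajectory arcs and subdividing as in §3. It is compact and subanalytic, hence finite. Edges not contained in $\Gamma_0$ are *free*. On free edges we put $J=J^0=\mathbf 1$.

Let $D_{ij}=d+\eta\lambda_{ij}+b_i-b_j$. Let $q$ be an off-diagonal matrix of 1-forms on $X\setminus\Gamma$, bounded and smooth up to the open edges. Let $r=r^\perp$ be a bounded smooth matrix on the open edges. For an off-diagonal matrix $f$, consider the problem
$$D_{ij}f_{ij}=q_{ij}\ \text{ along $ij$-trajectories},\qquad J^0f_+^\perp-f_-^\perp J^0=r\ \text{ on edges}.\tag{7}$$
The edge condition may fail at finitely many points.

**Lemma 5.** *Let $L<\infty$. Problem (7) over $\mathcal A_L$ has a bounded solution in which $f_{ij}$ is smooth off $\Gamma$ and finitely many compact $ij$-trajectory arcs. Piecewise smooth solutions are unique, even over $\mathcal A_L[\eta]$.*

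*There are constants $C$ and $R_1$, independent of $\Gamma$ and $L$, such that for $R\ge R_1$*
$$\sup\|f\|_R\le C\Big(\sup\|q\|_R+\sup_\pi\sum_{x\in\pi\cap\Gamma}\|r(x)\|_R\Big).\tag{8}$$
*Here $\pi$ runs over the pieces that avoid the vertices and are not contained in $\Gamma$.*

*Proof.* Let $\mathcal E_{ij}$ be the set of points reached with label $ij$ by broken trajectories of action at most $L$ that start at vertices of $\Gamma$. It is a finite union of compact $ij$-trajectory arcs.

Take $x\notin\Gamma\cup\mathcal E_{ij}$. The backward broken trajectories from $(x,ij)$ of action at most $L$ meet $\Gamma$ transversally, in finitely many points. Integrate (7) along them. At each crossing, solve the edge condition for the value on the outgoing side.

Transport over an arc of action $s$ multiplies by $T^s\exp\int(b_j-b_i)$. Since $T^L=0$, no initial value enters. So $f_{ij}(x)$ must equal a finite sum of integrals of $q$ and values of $r$. This proves uniqueness.

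Conversely, this sum solves (7). It is smooth, also up to generic points of the edges, because the crossings depend smoothly on $x$.

The part of the tree with action between $ks_0$ and $(k+1)s_0$ consists of at most $C^{k+1}$ pieces. Each carries a transport factor of norm at most $C^{k+1}e^{-Rks_0}$. Summing over $k$ gives (8). The right side of (8) is finite by Lemma 4. ∎

## 5. Solutions of every level

A *solution of level $L$* consists of an admissible graph $\Gamma$ and a bounded holomorphic off-diagonal matrix $u$ on $X\setminus\Gamma$, with entries in $T^c\mathcal A_L$. With $g=\mathbf 1+u$, we require two conditions:

* $G=Fg$ is a WKB frame.
* On every edge, $K=G_-^{-1}G_+=g_-^{-1}Jg_+$ satisfies $K^\perp=0$.

By (4), the first condition means that $\beta=b+\operatorname{diag}(ag)$ and
$$D_{ij}u_{ij}=q_{ij}(u):=u_{ij}(ag)_{jj}-(ag)_{ij}\qquad(i\ne j).\tag{9}$$
Thus $\hbar\,du$ is locally bounded, including near turning points. So $u$ has boundary values on the edges and in every sector at a vertex. By (9), it is smooth up to the open edges.

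Write $K=J^0+K^1$, so that $K^1\in T^c\mathcal A_L$. From $Jg_+=g_-K$ we get
$$J^0u_+-u_-J^0=K^1+u_-K^1-J^1g_+ .$$
The second condition is therefore equivalent to
$$J^0u_+^\perp-u_-^\perp J^0=r(u):=(u_-K^1-J^1g_+)^\perp.\tag{10}$$

Each of $a$, $J^1$, $u$ and $K^1$ is divisible by $T^c$. Hence **$q(u)$ and $r(u)$ are determined modulo $T^{L+c}$ by $u$ modulo $T^L$.** This drives the induction.

**Proposition 6.** *Every solution of level $L\ge c$ lifts to a solution of level $L+c$.*

Since $u=0$ on $X\setminus\Gamma_0$ is a solution of level $c$, we obtain a compatible sequence of solutions of levels $c,2c,3c,\dots$.

*Proof.* Solve (7) over $\mathcal A_{L+c}$ with data $q(u)$ and $r(u)$, and call the solution $\tilde u$. Add the arcs $\mathcal E_{ij}$ to $\Gamma$, and make all exceptional points vertices.

By uniqueness, $\tilde u\equiv u$ modulo $T^L$. So $q(\tilde u)=q(u)$, and $r(\tilde u)=r(u)$ on the old edges. On a new edge, $\tilde u^\perp$ is continuous. Also $r(\tilde u)=0$ there, because $\tilde K\equiv\mathbf 1$ modulo $T^L$. Thus (10) holds, and $\tilde K^\perp=0$ on all edges.

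It remains to prove (9), which so far is known only along trajectories. Put
$$E_{ij}=D_{ij}\tilde u_{ij}-q_{ij},\qquad E_{jj}=0 .$$
The form $E_{ij}$ vanishes along $ij$-trajectories, so $E_{ij}=f_{ij}\operatorname{Im}\lambda_{ij}$ for some function $f_{ij}$.

The connection $D_{ij}$ and the form $q_{ij}$ are holomorphic on a complex curve. Hence $D_{ij}E_{ij}=0$. As $\operatorname{Im}\lambda_{ij}$ is closed, this says that $D_{ij}f_{ij}=0$ along $ij$-trajectories.

Next, $E\equiv0$ modulo $T^L$, so $T^cE=0$. By (4) it follows that $\nabla\tilde G=\tilde G(\tilde\beta+E)$, with $\tilde\beta$ diagonal. Differentiate $\tilde G_+=\tilde G_-\tilde K$ along an edge:
$$\tilde K(\tilde\beta_++E_+)=(\tilde\beta_-+E_-)\tilde K+d\tilde K-\eta[\Lambda,\tilde K].$$
Since $\tilde K^\perp=0$, the $\perp$ part of this identity is $J^0E_+^\perp=E_-^\perp J^0$.

On each off-diagonal block for $\sim_e$, the form $\operatorname{Im}\lambda_{ij}|_e$ is nonzero and independent of $i,j$. Dividing by it gives $J^0f_+^\perp=f_-^\perp J^0$.

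So $f$ solves the homogeneous problem (7), and $f=0$ by Lemma 5. Thus (9) holds. In particular, $d\tilde u$ has type $(1,0)$, so $\tilde u$ is holomorphic. ∎

We record two facts about solutions. First, along an edge, (4) gives
$$dK_{ij}+(\eta\lambda_{ij}+\beta_{-,i}-\beta_{+,j})K_{ij}=0.\tag{11}$$
The same equation holds for $K^{-1}$, with the two sides exchanged.

Second, the cyclic product of the jump matrices around any vertex is $\mathbf 1$. This includes turning points, where $\hbar^NG^{\pm1}$ has a limit in each sector for large $N$, and the relabelling of sheets preserves clusters.

## 6. Estimates independent of the level

**Proposition 7.** *There is $R$, independent of $L$, such that every solution of level $L$ satisfies $\sup\|u\|_R\le\frac12$.*

*For a fixed compact analytic arc, the sum of $\|K-\mathbf 1\|_R$ over its crossings with free edges is bounded independently of $L$.*

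*Proof.* Write $\|\cdot\|=\|\cdot\|_R$, and put
$$\rho=e^{-cR}+\sup\|u\|.$$
Suppose for now that $\rho$ is smaller than a fixed small constant. Then $\beta$ is uniformly bounded, and $\|K^{\pm1}-(J^0)^{\pm1}\|\le C\rho$.

On a free edge, including its ends, put
$$\kappa_{ij}=\|K_{ij}\|+\|(K^{-1})_{ij}\|,\qquad w=\sum_{i\ne j}\kappa_{ij}.$$
Off $\Gamma$ put $K=\mathbf 1$. The diagonal of $g_+=g_-K$ gives
$$K_{jj}-1=-\sum_{k\ne j}(u_-)_{jk}K_{kj}.$$
Hence $\|K^{\pm1}-\mathbf 1\|\le Cw$. Also $w\le C\rho$.

**Sources.** Let $v$ be a vertex of $\Gamma$ that is not a vertex of $\Gamma_0$. Let $\ell_1,\ell_2,\dots$ be the distinct unoriented trajectory germs through $v$ that are not contained in $\Gamma_0$. There are fewer than $n^2$ of them. Let $w_s$ be the sum of the values of $w$ at $v$ on the two halves of $\ell_s$. Define
$$\sigma(v)=\begin{cases}\sum_{s\ne t}w_sw_t,&v\notin\Gamma_0,\\ \rho\sum_sw_s,&v\text{ inside an edge of }\Gamma_0.\end{cases}$$
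For a vertex of $\Gamma_0$, put $\sigma(v)=\rho$. Finally, put $Q=\sum_v\sigma(v)$.

**Vertices off $\Gamma_0$.** Coorient each $\ell_s$, and let $K_s',K_s''$ be the jumps on its two halves. The cyclic product contains $K_s'$ and $(K_s'')^{-1}$.

Interchanging factors that belong to different germs changes the product by $O(\sigma)$. Bring the two factors of each germ together, and call their product $\mathbf 1+\Delta_s$. Then $\Delta_s=O(w_s)$ and $\sum_s\Delta_s=O(\sigma)$.

The difference $K_s'-K_s''$ equals $\Delta_sK_s''$ or $K_s''\Delta_s$. Therefore
$$K_s'-K_s''=-\sum_{t\ne s}\Delta_t+O(\sigma).$$
If $\ell_s$ is the $ij$-trajectory, then $(\Delta_t)_{ij}=0$ for $t\ne s$, because $K^\perp=0$ on $\ell_t$. Using both coorientations, we get
$$\kappa_{ij}^{\rm out}\le\kappa_{ij}^{\rm in}+C\sigma(v).\tag{12}$$
The coefficient of $\kappa_{ij}^{\rm in}$ is exactly $1$. So no constant accumulates, however many such vertices a trajectory meets.

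**Vertices inside an edge of $\Gamma_0$.** Every $\ell_s$ crosses that edge transversally. Let $K',K''$ be the jumps on the two halves of the edge. Let $\alpha_\pm$ be the sums of the terms $K^{\pm1}-\mathbf 1$ for the free half-edges on its two sides. The cyclic relation gives
$$K'-K''=\alpha_-J^0+J^0\alpha_++O(\sigma).$$
The $\perp$ part of the left side vanishes. On the free half-edges, $(K^{-1})_{ij}=-K_{ij}+O(\sigma)$. Thus
$$\kappa_{ij}^{\rm out}\le C\sum\kappa_{i'j'}^{\rm in}+C\sigma(v),\tag{13}$$
where the sum runs over the labels from which a broken trajectory may continue as $ij$.

**Vertices of $\Gamma_0$.** Here we simply use $\kappa^{\rm out}_{ij}\le C\rho=C\sigma(v)$.

**Summation.** Follow (11), (12) and (13) backward from a point $x$ of a free edge. For $R$ larger than a fixed constant, the remainder tends to zero, and we obtain
$$\kappa_{ij}(x)\le\sum_v\sigma(v)\sum_\gamma C^{1+s(\gamma)}e^{-Rs(\gamma)}.$$
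Here $\gamma$ runs over the broken trajectories from $v$ to $(x,ij)$, and $s(\gamma)$ is the action.

Cut the forward tree of each $v$ into pieces, as in Lemma 5. This gives a countable family of pieces $\pi$ with weights $\mu_\pi\ge0$, such that
$$\sum_\pi\mu_\pi\le CQ,\qquad w(x)\le\sum_{\pi\ni x}\mu_\pi .\tag{14}$$
The last sum includes only pieces that lie along the curve germ of the edge at $x$.

By Lemma 4, each pair of pieces contributes to $\sigma(v)$ for at most $N$ vertices off $\Gamma_0$. Each piece contributes at no more than $N$ vertices inside edges of $\Gamma_0$. Hence
$$Q\le C(\rho+\rho Q+Q^2).\tag{15}$$

Next apply (8) to (9) and (10). The data satisfy:

- $\|q\|\le Ce^{-cR}$;
- $\|r\|\le C(e^{-cR}+\rho^2)$ on $\Gamma_0$;
- $\|r\|\le C\rho w$ on free edges.

By (14) and Lemma 4, the sum of $w$ over the crossings of any piece is at most $CQ$. Therefore
$$\rho\le C(e^{-cR}+\rho^2+\rho Q).\tag{16}$$

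**Continuity argument.** By (15) and (16), there are constants $\epsilon_0,C_0,R_2$, independent of $L$, such that for $R\ge R_2$
$$\rho+Q\le\epsilon_0\quad\Longrightarrow\quad\rho+Q\le C_0e^{-cR}\le\epsilon_0/2 .$$
For a fixed solution, $Q$ is a finite sum. So by (2), $\rho+Q$ is continuous in $R$ and tends to $0$ as $R\to\infty$. It follows that $\rho+Q\le C_0e^{-cR}$ for all $R\ge R_2$.

The last assertion follows from (14) and Lemma 4. ∎

## 7. The jumps lie on the network

**Proposition 8.** *At every ordinary point $x$ of a closed edge, and for $i\ne j$, both $K_{ij}$ and $(K^{-1})_{ij}$ have valuation at least $m_{ij}(x)$.*

*Proof.* Only labels with $i\sim_ej$ matter. For such a label, orient $e$ as an $ij$-trajectory.

At a turning point $v$, put $m_{ij}(v)=0$ if $i,j$ lie in one cluster. Otherwise, let $m_{ij}(v)$ be the infimum of the masses of the walls ending at $v$.

By (11), the valuation grows along $e$ by at least the action. By (W1) and (W3), $m_{ij}$ grows along the closed edge by at most the action. So it suffices to prove the claim at initial vertices.

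Suppose it fails. Choose a failure of least valuation $\nu_0$, at an initial vertex $v$ with label $ij$. Call an off-diagonal $kl$ entry of a jump at $v$ *bad* if its valuation is less than $m_{kl}(v)$.

A bad entry on an outgoing half-edge has valuation at least $\nu_0$. A bad entry on an incoming half-edge has valuation greater than $\nu_0$, because it was already bad at the initial vertex of that edge. We now compute modulo $T^{\nu_0+\epsilon}$ for small $\epsilon>0$. The incoming bad entries then disappear.

**Case 1: $v$ is ordinary.** All jumps $K_h$ at $v$ are diagonal modulo $T^\epsilon$. Rescale $G$ in each sector by a diagonal matrix, so that $K_h\equiv\mathbf 1$ modulo $T^\epsilon$. This does not change the valuations of the entries.

Split $K_h=K_h^{\rm g}+K_h^{\rm b}$, where $K_h^{\rm b}$ consists of the bad entries. The cyclic relation becomes
$$\mathbf 1=\prod_hK_h^{\rm g}+\sum_hK_h^{\rm b}.$$
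By (W2), $m_{kl}\le m_{kk'}+m_{k'l}$ at $v$ for distinct indices. So the $ij$ entry of the product has valuation at least $m_{ij}(v)>\nu_0$.

Only one outgoing half-edge has label $ij$. Its $ij$ entry therefore vanishes modulo $T^{\nu_0+\epsilon}$. Going around $v$ in the other direction gives the same conclusion for the inverse jump. This contradicts the choice of $\nu_0$.

**Case 2: $v$ is a turning point.** Then $i$ and $j$ lie in different clusters $I$ and $I'$, and $\nu_0\ge c$. Modulo $T^\epsilon$, each jump is the integer matrix $J^0(v)^{\pm1}$, which preserves clusters. Modulo $T^{\nu_0+\epsilon}$, the only nonzero entries between different clusters are the outgoing bad ones.

All trajectories leaving $v$ with label in $I\times I'$ are tangent to one ray. A thin sector about this ray contains exactly one of them for each label $kl$. Let $z_{kl}$ be the corresponding entry. The $(I,I')$ block of the cyclic relation reduces to
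$$\sum_{k\in I,\ l\in I'}z_{kl}\,U_{kl}\,e_{kl}\,U'_{kl}=0,\tag{17}$$
where $U_{kl}$ and $U'_{kl}$ are products of the matrices $J^0(v)^{\pm1}$ of the primary edges in the sector.

If the sector is thin enough, these edges are tangent to the ray. If $S_{k_1k_2}>0$ on one of them, the leading Puiseux term shows that $\operatorname{Re}S_{k_1k_2}>0$ on the ray near $v$.

Order the sheets by $\operatorname{Re}S_k$ at a point of the ray near $v$. Then all $U_{kl}$ and $U'_{kl}$ are upper triangular, with diagonal entries $\pm1$. So (17) is a triangular system for the $z_{kl}$, and they all vanish. The same holds for the inverse jumps. This is again a contradiction. ∎

## 8. Proof of the theorem

We use the compatible solutions of Proposition 6, reduced modulo $T^L$ for arbitrary $L$. A compatible family in the algebras $\mathcal A_L$ that is bounded in $\|\cdot\|_R$ defines an element of $H^\infty(\operatorname{Re}\eta>R)$. Its kernel lies in $L^2(e^{-2R\xi}d\xi)$. So its Laplace integral converges absolutely for $\operatorname{Re}\eta>R$.

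By Propositions 3 and 7, $G^{\pm1}$ are bounded independently of $L$ on compact sets of ordinary points. The Neumann series in Corollary 2 gives the same for the inverses of the principal minors, after we increase $R$ depending on the compact set.

**Part (a).** Let $L<m(x)$. By Proposition 8, all jumps are diagonal modulo $T^L$ in a neighbourhood of $x$. For an incoming edge, we use here that $m_{ij}\ge m(x)-s$ at action $s$ before $x$.

So $Y=G(\operatorname{diag}G)^{-1}$ has no jumps near $x$. It is bounded, and by (3), $\hbar Y$ is continuous across the edges. By Morera's theorem and removal of isolated singularities, $Y$ is holomorphic near $x$.

By Lemma 1, $Y(x)$ has entries in $\mathcal O_L$ and expansion $\hat Y(x)$. Hence
$$Ye_{jj}Y^{-1}=Ge_{jj}G^{-1}$$
has entries in $\mathcal O_L$ and expansion $\hat P_j(x)$. This gives the continuation along $[0,m(x))$.

If $x\notin W_0$, this holds for every $L$, with a bound independent of $L$. So $\hat P_j(x)$ is Borel summable.

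On a small disc disjoint from $W_0$, the limit $Y$ is a bounded holomorphic solution over $H^\infty(\operatorname{Re}\eta>R)$. Lemma 1, with $L=\infty$ and $R$ in place of $R_0$, gives the half-strip. The matrix $Y\exp\int(\eta\Lambda+\operatorname{diag}BY)$ is then an exact solution of (1), and it is the Borel sum of the formal one.

**Part (b).** The graphs of all levels together have countably many edges and vertices. Perturb $\gamma$ to a piecewise analytic path that runs along no edge and whose interior avoids all vertices. At each level it has finitely many crossings.

Along $\gamma$ put $\tilde G=G\,d$, with $d$ diagonal and determined by three conditions:

* $\operatorname{diag}\tilde G=\mathbf 1$ at the start;
* $\nabla\tilde G=0$ between crossings;
* each jump $\tilde K=d_-^{-1}Kd_+$ has diagonal $\mathbf 1$.

Thus $d$ is the product of an initial factor, the factor $\exp(-\int\beta)$, and the factors $(\operatorname{diag}K)^{-1}$. By Proposition 7, both $\|d^{\pm1}\|_R$ and $\sum\|\tilde K-\mathbf 1\|_R$ are bounded independently of $L$. So $\tilde G$ is bounded independently of $L$.

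It remains to show that, off the crossings, $\tilde G$ has entries in $\mathcal O_L$ and expansion $\hat G$. Write $\tilde G=Y\delta$ as in Corollary 2. Between crossings,
$$d\delta=\operatorname{diag}(BY)\,\delta,$$
and this equation propagates the assertion. It does so at the two endpoints as well, since $Y$ is holomorphic near them by part (a).

Consider a crossing. Since $\theta\notin\Theta$, the labels of the walls through it contain no cycle. By Proposition 8 and (11), we can order the sheets so that $K$ is upper triangular on the edge near the crossing.

For each $k$, the span of the first $k$ columns of $G$ therefore has no jump. By Corollary 2, this span is the graph of a bounded solution $Z$ of (3). As in part (a), $Z$ is holomorphic across the edge. By Lemma 1, it has entries in $\mathcal O_L$, uniformly near the crossing.

The leading $k\times k$ minor $\Delta_k(\tilde G)$ has no jump, because $\tilde K$ is unipotent upper triangular. On both sides it satisfies
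$$d\Delta_k=\operatorname{tr}(B_{11}+B_{12}Z)\,\Delta_k .$$
The formal minor satisfies the same equation with $\hat Z$. So after the crossing, $\Delta_k(\tilde G)$ still lies in $\mathcal O_L$ and has the correct expansion. Since
$$\Delta_k(\tilde G)=\Delta_k(Y)\,\delta_1\cdots\delta_k,$$
the same is true of each $\delta_k$. This proves (b).

**Part (c).** Choose a frame along $\gamma$. At every level, and off the crossings,
$$\tilde G(t)=\tilde G(0)+\eta\int_0^t(A\tilde G-\tilde G\Lambda)+\sum_{t'<t}\tilde G(t'-)\,(\tilde K_{t'}-\mathbf 1).$$
The uniform bounds in part (b) let us pass to $L=\infty$. So the identity holds for each $\eta$ with $\operatorname{Re}\eta>R$, and the sum converges absolutely.

Put $S(t)=\int_0^t\Lambda$, and let $\operatorname{Hol}_t$ be parallel transport along $\gamma|_{[0,t]}$. The function
$$t\longmapsto(\operatorname{Hol}_t\Psi_0)^{-1}\,\tilde G(t)\,e^{\eta S(t)}$$
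starts at $\mathbf 1$, has bounded variation, and has a purely atomic derivative. At each crossing it is multiplied on the right by
$$C_t=e^{-\eta S(t)}\tilde K_t\,e^{\eta S(t)}.$$
It therefore equals the ordered product of the $C_t$. Proposition 8 gives the stated support of $C_t-\mathbf 1$, and the absence of cycles gives unipotence. ∎
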